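\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Observation}[Theorem]{Observation}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Contractible affine varieties\\ of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over the field $\C$, we study the {\sl Generalized Van de Ven Question}, which asks whether smooth contractible affine varieties are rational, and we show that such a variety can even be birational to a projective manifold of general type.

First, we construct an acyclic threefold which has an \'etale covering of general type. Next, we make the covering group permute many copies of a plane quartic, and we impose one Fermat-type equation. The permutations are invisible in homology, but they produce many pluricanonical forms. Lastly, a Weil restriction kills the fundamental group. The construction is effective, and gives examples in every dimension $n\geqslant 2\cdot 10^7$.
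\end{abstract}

\maketitle

\section{\bf Introduction}

The topology of a complex algebraic variety often restricts its function field. The simplest topology is that of an {\sl acyclic} variety, namely one having the integral homology of a point. A smooth acyclic curve is the affine line. In any dimension, Hodge theory shows that a smooth projective compactification of a smooth acyclic variety carries no nonzero holomorphic form of positive degree, just like a rational manifold. The study of such compactifications by Van de Ven~\cite{VdV} led to the following problem, for which we refer to the surveys~\cite{Zaidenberg, AO}.

\medskip\noindent
{\bf Generalized Van de Ven Question.}
Is every smooth contractible complex affine variety rational?

\medskip
In dimension two, Ramanujam~\cite{Ramanujam} found a smooth contractible affine surface which is not the plane, and many more were constructed by tom Dieck and Petrie~\cite{tDP1, tDP2}, among others. Nevertheless, the answer there is positive.

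\begin{Theorem}[Gurjar--Shastri~\cite{GS}]
Every smooth acyclic complex surface is rational.
\end{Theorem}

In higher dimensions, one may ask more precisely how large the Kodaira dimension of a contractible variety can be. Throughout this paper, a variety is said to be {\sl of general type} if its smooth projective birational models are. This is much stronger than being of logarithmic general type: Ramanujam's surface has the latter property, and it is rational. To our knowledge, no smooth contractible variety of general type was known.

\begin{Theorem}\label{main}
For every $n\geqslant 2\cdot 10^7$, there exist smooth contractible complex affine varieties of dimension $n$ which are of general type. For each such $n$, they fall into infinitely many birational classes.
\end{Theorem}

In these dimensions, rationality therefore fails as badly as the Kodaira dimension allows. Recall that a smooth contractible affine variety of dimension $n\geqslant 3$ is diffeomorphic to $\C^n$ (see~\cite{Zaidenberg}). Thus we obtain exotic affine spaces whose compactifications are covered neither by rational nor by elliptic curves, and whose function fields have only finitely many $\C$-automorphisms.

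Most of the work goes into the homological version.

\begin{Theorem}\label{acyclic}
There exists a smooth acyclic complex affine variety $X$ of general type, of dimension $9\,636\,484$.
\end{Theorem}

Our proof relies on four classical ingredients.

\begin{itemize}
\smallskip\item[{\bf (1)}]
The construction of acyclic surfaces by cutting the cycles of an arrangement of rational curves~\cite{Ramanujam, tDP2}. Examples of logarithmic general type with infinite fundamental group have been obtained in this way by R.~Aguilar Aguilar.

\smallskip\item[{\bf (2)}]
The surfaces of tom Dieck and Petrie~\cite{tDP1}, in which a Fermat-type curve degenerates smoothly to an affine line.

\smallskip\item[{\bf (3)}]
N\'eron's dilatations and Weil restrictions~\cite{BLR}.

\smallskip\item[{\bf (4)}]
The principle that invariant pluricanonical forms descend to a quotient when the group acts on sufficiently many factors, as in the Reid--Tai criterion and in the work of Caporaso, Harris and Mazur~\cite{CHM}.
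\end{itemize}

\smallskip
We have not tried to minimize the dimension, and we do not know whether Theorem~\ref{main} holds in dimension three. Our examples contain affine lines, so they are not Kobayashi hyperbolic.

\medskip
Here is the plan. Section~\ref{strategy} explains the mechanism. In Sections~\ref{quartic} and~\ref{threefold} we prepare two building blocks, a plane quartic and an acyclic threefold. They are assembled into an acyclic variety $X$ in Section~\ref{equation}, and in Section~\ref{forms} we exhibit enough pluricanonical forms on $X$ to obtain Theorem~\ref{acyclic}. Theorem~\ref{main} is deduced in Section~\ref{killing}. Some auxiliary statements are postponed to Section~\ref{details}.

\section{\bf General Strategy}\label{strategy}

Let $W$ be a smooth acyclic affine variety with a regular function $M$, and let $a\neq b$ be two primes. Over $\{M\neq 0\}$, consider the family of Fermat-type curves:
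\[
\xi^a-\eta^b\,=\,M,
\]
and complete it by affine lines over $\{M=0\}$. The total space is again acyclic, provided that certain rank one local systems on $\{M\neq0\}$, pulled back by $M$, have no cohomology. This happens for instance when $W=\C\times W'$ and $M=t\cdot F$, where $t$ is the coordinate of $\C$ and $F$ is a function on $W'$. But then the total space is covered by rational curves in the $t$-direction.

To destroy these curves, we replace $\C$ by an acyclic threefold $T$ with a smooth function $t$ whose fibres are all acyclic. Homologically, $T$ behaves like the $t$-line. However, it has an \'etale Galois covering $\widetilde T$ of general type. We let the Galois group $G$ permute $N$ copies of $\C^2$, and we take:
\[
W\,=\,\big(\widetilde T\times(\C^2)^N\big)\big/G,
\qquad
M\,=\,t\cdot f(x_1,y_1)\cdots f(x_N,y_N).
\]
For large $N$, the pluricanonical forms of $\widetilde T$ become available on the quotient.

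The danger is that the homology of $\widetilde T$ also appears. It does not, if the twisted cohomology of $\{f\neq0\}$ has {\sl rank one}. Indeed, its $N$-th tensor power is then a rank one local system on $T$, which must be constant since $T$ is acyclic.

It remains to find a polynomial $f$ with so little cohomology, yet positive enough to give general type in the directions $x_i,y_i$. A rational quartic with two cusps and one node meets both requirements.

\medskip
From now on, $\Lambda=\overline{\F}_\ell$, where $\ell$ is an arbitrary prime. By Poincar\'e duality and universal coefficients, a smooth variety is acyclic if and only if $H^*_c(-,\Lambda)$ has total dimension one for every $\ell$. For $\zeta\in\Lambda^*$, we denote by $\cL_\zeta$ the rank one local system on $\C^*$ with monodromy $\zeta$. For invertible functions $g_1,g_2$ one has $(g_1g_2)^*\cL_\zeta\cong g_1^*\cL_\zeta\otimes g_2^*\cL_\zeta$.

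\section{\bf A Quartic with Rank One Cohomology}\label{quartic}

Let $f$ be the discriminant of $\tau^4+\tau^2+x\tau+y$, namely:
\[
f(x,y)\,=\,256\,y^3-128\,y^2+144\,x^2y-27\,x^4-4\,x^2+16\,y.
\]
Denote by $L\subset\PP^2$ the line at infinity and by $\Delta\subset \PP^2$ the closure of $\{f=0\}$, and set:
\[
Q\,:=\,\{f\neq0\}\ \subset\ \C^2.
\]
For every $c\in\C$, the projective quartic $f=c$ meets $L$ only at $[0:1:0]$, and it is smooth there. Hence it is reduced and irreducible.

The affine part of $\Delta$ is parametrized by:
\[
x=-4\tau^3-2\tau,\qquad y=3\tau^4+\tau^2,\qquad\text{with}\quad dy/dx=-\tau.
\]
It has two ordinary cusps, at $\tau^2=-1/6$, and one node, where the two parameters $\tau^2=-1/2$ meet. Since a quartic has arithmetic genus three, there is no other singularity. Therefore $\{f=0\}$ has Euler characteristic $0$, and $\chi(Q)=1$.

\begin{Proposition}\label{rank one}
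There exists an integer $\epsilon\geqslant1$, independent of $\ell$, such that for every $\zeta\in\Lambda^*$ with $\zeta^\epsilon\neq1$, the cohomology $H^*_c(Q,f^*\cL_\zeta)$ is one-dimensional and concentrated in degree $2$.
\end{Proposition}

\begin{proof}
Let $D^*$ be a small punctured disc around $0$, over which $f$ is a locally trivial fibration with fibre $\Phi$. The homology of $\Phi$ is torsion free. By the monodromy theorem, there is an $\epsilon$ such that all eigenvalues of the monodromy on $H_*(\Phi,\C)$ are $\epsilon$-th roots of unity. Reducing the characteristic polynomial modulo $\ell$, we see that the same holds on $H_*(\Phi,\Lambda)$. The Wang sequence now gives:
\[
H_*\big(f^{-1}(D^*),\,f^*\cL_\zeta\big)\,=\,0
\qquad(\zeta^\epsilon\neq1).
\]

We use Nori's lemma~\cite[Lemma~1.5]{Nori}: for a surjective morphism of smooth connected varieties with connected general fibre, all of whose fibres have a reduced component, the fundamental groups of the general fibre, of the source and of the target form a right exact sequence. Applied to $f\colon Q\to\C^*$, it shows that $\pi_1(f^{-1}(D^*))\to\pi_1(Q)$ is surjective. Hence $H_k(Q,f^*\cL_\zeta)=0$ for $k=0,1$.

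These groups also vanish for $k>2$, because $Q$ is an affine surface. Thus $H_2$ has dimension $\chi(Q)=1$, and Poincar\'e duality concludes the proof.
\end{proof}

Next, we record the positivity of $\Delta$. Let $E$ be a prime divisor on a smooth birational model over $\PP^2$, and let $w=\ord_E$. Denote by $\A_{\PP^2}(w)$ its usual log discrepancy, and put:
\[
\mathsf{a}(w)\,:=\,\A_{\PP^2}(w)-\tfrac45\,w(\Delta).
\]

\begin{Observation}\label{plane estimates}
For every such $w$, one has:
\begin{itemize}
\item[{\bf (i)}] $\mathsf{a}(w)\geqslant w(\Delta)/30$;
\item[{\bf (ii)}] $\mathsf{a}(w)\geqslant1$, if $w(\Delta)=0$ or if the centre of $w$ lies in $L$;
\item[{\bf (iii)}] $\mathsf{a}(w)\geqslant1/5$.
\end{itemize}
\end{Observation}

\begin{proof}
The log canonical thresholds of a node and of an ordinary cusp are $1$ and $5/6$. Hence $\A_{\PP^2}(w)\geqslant\frac56\,w(\Delta)$, which is {\bf (i)}.

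Assertion {\bf (ii)} is clear if $w(\Delta)=0$. Otherwise the centre is the smooth point $[0:1:0]$ of $\Delta$. In local coordinates $z_1,z_2$ at this point with $\Delta=\{z_1=0\}$, we get $\A_{\PP^2}(w)\geqslant w(z_1)+w(z_2)\geqslant w(\Delta)+1$.

By {\bf (i)} and {\bf (ii)}, the number $\mathsf{a}(w)\in\frac15\Z$ is positive, whence {\bf (iii)}.
\end{proof}

\section{\bf An Acyclic Threefold with a Covering of General Type}\label{threefold}

\subsection{An acyclic surface}
Fix three distinct points $o_1,o_2,o_3\in\PP^1$, and set:
\[
U\,:=\,\big(\PP^1\setminus\{o_1,o_2,o_3\}\big)^2.
\]
Then $\pi_1(U)$ is the product of two free groups, generated by loops $\alpha_i$ and $\beta_j$ around the punctures of the two factors, with $\alpha_1\alpha_2\alpha_3=\beta_1\beta_2\beta_3=1$.

Let $r,s$ be coprime positive integers. By repeatedly blowing up nodes of the boundary above the corner $(o_i,o_j)$, one extracts a curve along which the two local coordinates vanish to orders $r$ and $s$. Removing its two nodes, we get a copy of $\C^*$ which can be attached to $U$, with meridian conjugate to $\alpha_i^r\beta_j^s$. Let:
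\[
P\,:=\,U\cup E_1\cup E_2\cup E_3\cup E_4
\]
be the smooth quasi-projective surface obtained by attaching the four such curves with meridians:
\begin{equation}\label{meridians}
\alpha_1^2\,\beta_2^5,\qquad
\alpha_1^2\,\beta_3^7,\qquad
\alpha_2^3\,\beta_3^7,\qquad
\alpha_3^7\,\beta_1^{17}.
\end{equation}

\begin{Proposition}\label{P}
The surface $P$ is acyclic and affine.
\end{Proposition}

\begin{proof}
By the Thom isomorphism, $H_k(P,U)=\bigoplus_\nu H_{k-2}(E_\nu)$. So acyclicity amounts to the bijectivity of the two boundary maps:
\[
\textstyle\bigoplus_\nu H_1(E_\nu)\longrightarrow H_2(U),
\qquad
\bigoplus_\nu H_0(E_\nu)\longrightarrow H_1(U).
\]
Up to sign, the first one sends the generators to the small tori around the four corners:
\[
\alpha_1\otimes\beta_2,\qquad
\alpha_1\otimes\beta_3,\qquad
\alpha_2\otimes\beta_3,\qquad
\alpha_3\otimes\beta_1=(\alpha_1+\alpha_2)\otimes(\beta_2+\beta_3),
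\]
and these form a basis of $H_2(U)$. The second one sends the generators to the meridians~\eqref{meridians}. In the basis $\alpha_1,\alpha_2,\beta_2,\beta_3$, its determinant is:
\[
\begin{vmatrix}
2&0&5&0\\
2&0&0&7\\
0&3&0&7\\
-7&-7&-17&-17
\end{vmatrix}
\,=\,7\,(105+70)-17\,(42+30)\,=\,1.
\]
Lastly, every smooth acyclic surface is affine, by a theorem of Fujita~\cite[\S2]{Fujita}.
\end{proof}

\subsection{A finite quotient of its fundamental group}
In $\mathrm{SL}_2(\F_7)$, take:
\[
A_1=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
A_2=\begin{pmatrix}0&-1\\1&1\end{pmatrix},\qquad
A_3=\begin{pmatrix}1&-1\\0&1\end{pmatrix}.
\]
They satisfy $A_1A_2A_3=1$, $A_1^2=A_2^3=-1$ and $A_3^7=1$.

Since $238=2\cdot7\cdot17$, there exist $\lambda,\mu\in\F_{239}^*$ of orders $17$ and $7$. Set:
\[
B_1=\begin{pmatrix}\lambda&1\\0&\lambda^{-1}\end{pmatrix},\qquad
B_3=\begin{pmatrix}\mu&0\\c&\mu^{-1}\end{pmatrix},\qquad
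B_2=(B_3B_1)^{-1},
\]
where $c$ is chosen so that the trace $\lambda\mu+(\lambda\mu)^{-1}+c$ of $B_2$ equals $15$. As $15^2+15=1$ in $\F_{239}$, the eigenvalues of $B_2$ are primitive fifth roots of unity. Thus $B_1B_2B_3=1$, and the images of $B_1,B_2,B_3$ in $\mathrm{PSL}_2(\F_{239})$ have orders $17,5,7$.

Now define $\rho\colon\pi_1(U)\to\mathrm{SL}_2(\F_7)\times\mathrm{PSL}_2(\F_{239})$ by:
\[
\alpha_i\mapsto(A_i,1),\qquad
\beta_1\mapsto(1,B_1),\qquad
\beta_2\mapsto(-1,B_2),\qquad
\beta_3\mapsto(-1,B_3).
\]
The four meridians~\eqref{meridians} are sent to $1$, so $\rho$ factors through $\pi_1(P)$. Let $G$ be its image. It contains the {\sl central} involution:
\[
\varsigma\,:=\,\rho(\alpha_1^2)\,=\,(-1,1).
\]

\subsection{A central twist}
We now use $\varsigma$ to ramify the covering in a third direction, while keeping it \'etale.

\begin{Proposition}\label{T}
There exist a smooth acyclic affine threefold $T$, a smooth morphism $t\colon T\to\C$ all of whose fibres are acyclic, and a connected \'etale Galois covering $\widetilde T\to T$ with group $G$, such that $\widetilde T$ is of general type.
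\end{Proposition}

\begin{proof}
Put $C^\circ:=\C\setminus\{1,\dots,6\}$, with standard loops $\gamma_1,\dots,\gamma_6$ around the punctures. For $k=1,\dots,6$, consider an arc in $U\subset P$, defined for $t\neq k$ near $k$, whose second coordinate is constant and whose first coordinate has local parameter $(t-k)^2$ at $o_1$.

By Proposition~\ref{dilatation} below, $P\times C^\circ\to C^\circ$ extends to a smooth morphism $t\colon T\to\C$, with $T$ affine, whose six new fibres are affine planes and for which the six arcs extend to local sections. All fibres are acyclic, hence so is $T$, by Observation~\ref{acyclic fibres}.

Since $\varsigma$ is central, we may extend $\rho$ to $\pi_1(P\times C^\circ)$ by setting $\rho(\gamma_k):=\varsigma$. The $k$-th section is transversal to the $k$-th new fibre, so the meridian of this fibre is conjugate to $\alpha_1^2\,\gamma_k$. It is sent to $\varsigma^2=1$. Therefore $\rho$ induces a surjection $\pi_1(T)\to G$, which defines $\widetilde T$.

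The projection of $\rho$ to $\mathrm{PSL}_2(\F_7)$ only involves the $\alpha_i$, and its projection to $\mathrm{PSL}_2(\F_{239})$ only involves the $\beta_j$. They define Galois coverings $C_1,C_2$ of $\PP^1$ with ramification indices $(2,3,7)$ and $(17,5,7)$, both of genus $\geqslant2$, and a dominant rational map:
\[
\widetilde T\ \dashrightarrow\ C_1\times C_2.
\]
Each component of a general fibre is birational to the double covering of the $t$-line branched at $1,\dots,6$, which has genus two. After Stein factorization, $\widetilde T$ is thus birationally a genus two fibration over a surface of general type. For fibrations in curves, the Kodaira dimension of the total space is at least the sum of those of the base and of the general fibre~\cite{Viehweg}. Hence $\widetilde T$ is of general type.
\end{proof}

\section{\bf A Twisted Fermat-Type Equation}\label{equation}

\subsection{Construction}
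Every element of $G$ has order at most $e_0:=14\cdot239=3346$, and $G$ acts faithfully on the set:
\[
I_0\,:=\,\big(\F_7^2\setminus\{0\}\big)\sqcup\PP^1(\F_{239}),
\]
which has $288$ elements. Let $I$ be the disjoint union of $5\,e_0$ copies of $I_0$, and put:
\[
N\,:=\,|I|\,=\,4\,818\,240.
\]
Letting $G$ permute the factors of $(\C^2)^I$, we obtain a vector bundle over $T$:
\[
W\,:=\,\big(\widetilde T\times(\C^2)^I\big)\big/G.
\]
It is a smooth acyclic affine variety, which carries the regular functions:
\[
F\,:=\,\prod_{i\in I}f(x_i,y_i),
\qquad
M\,:=\,t\cdot F.
\]

Choose two distinct primes $a,b>30$ which do not divide the integer $\epsilon$ of Proposition~\ref{rank one}. The surface of tom Dieck and Petrie is defined by the polynomial equation:
\[
S\,:=\,\Big\{(z,p,q)\in\C^3\,:\ \frac{(1+zp)^a-(1+zq)^b}{z}=1\Big\}.
\]
Write $\xi:=1+zp$ and $\eta:=1+zq$. The fibre of $z\colon S\to\C$ over $z\neq0$ is the curve $\xi^a-\eta^b=z$, and the fibre over $0$ is the line $ap-bq=1$. So this morphism is smooth, with irreducible fibres. We define:
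\[
X\,:=\,W\times_{\C}S\,=\,\{M=z\}\ \subset\ W\times S.
\]
Then $X$ is affine and smooth over $W$, of dimension $2N+4=9\,636\,484$, and on $X$ we have:
\begin{equation}\label{Fermat}
\xi^a-\eta^b\,=\,M\,=\,t\,\prod_{i\in I}f(x_i,y_i).
\end{equation}

\subsection{Acyclicity}

\begin{Proposition}\label{vanishing}
Let $W^\circ:=\{M\neq0\}\subset W$. If $\zeta^\epsilon\neq1$, then $H^*_c(W^\circ,M^*\cL_\zeta)=0$.
\end{Proposition}

\begin{proof}
Consider the projection $\varpi\colon\{F\neq0\}\to T$. Locally on $T$, it is a product with fibre $Q^I$, on which $F^*\cL_\zeta$ is the exterior tensor product of $N$ copies of $f^*\cL_\zeta$. By Proposition~\ref{rank one} and the K\"unneth formula:
\[
R\varpi_!\,F^*\cL_\zeta\,\cong\,\mathcal{M}[-2N],
\]
where $\mathcal M$ is a local system of rank one on the whole of $T$. Since $H_1(T,\Z)=0$, it is constant.

Now $M^*\cL_\zeta\cong t^*\cL_\zeta\otimes F^*\cL_\zeta$. The projection formula, followed by Observation~\ref{acyclic fibres} for the morphism $t$, yields:
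\[
H^k_c(W^\circ,M^*\cL_\zeta)
\,\cong\,H_c^{k-2N}\big(T\setminus t^{-1}(0),\,t^*\cL_\zeta\big)
\,\cong\,H_c^{k-2N-4}(\C^*,\cL_\zeta).
\]
The last group vanishes because $\zeta\neq1$.
\end{proof}

\begin{Proposition}\label{X acyclic}
The variety $X$ is acyclic.
\end{Proposition}

\begin{proof}
Let $\pi\colon X\to W$ be the projection. Its fibres are smooth irreducible affine curves, so $R^0\pi_!\Lambda=0$, and the trace map gives $R^2\pi_!\Lambda\cong\Lambda$. The sheaf $R^1\pi_!\Lambda$ vanishes on $\{M=0\}$, where the fibres are affine lines. On $W^\circ$ it equals $M^*\mathcal H$, where $\mathcal H$ is the local system on $\C^*$ formed by the groups $H^1_c(\{\xi^a-\eta^b=z\},\Lambda)$.

By the Pham--Brieskorn formula~\cite[\S9]{Milnor}, the characteristic polynomial of the integral monodromy of this family is the $ab$-th cyclotomic polynomial. Hence $\mathcal H$ is an iterated extension of local systems $\cL_\zeta$, where $\zeta\in\Lambda$ is a root of that polynomial. Such a root has order $b$ if $\ell=a$, order $a$ if $\ell=b$, and order $ab$ otherwise. In every case $\zeta^\epsilon\neq1$.

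Proposition~\ref{vanishing} thus gives $H^*_c(W,R^1\pi_!\Lambda)=0$, and consequently:
\[
H^k_c(X,\Lambda)\,\cong\,H^{k-2}_c(W,\Lambda)
\]
for all $k$ and all $\ell$. Since $W$ is acyclic, so is $X$.
\end{proof}

\section{\bf Pluricanonical Forms}\label{forms}

\subsection{Log discrepancies}
Let $K$ be the function field of a complex variety of dimension $d$. By a {\sl divisorial valuation} we mean $v=c\cdot\ord_E$, where $c>0$ is rational and $E$ is a prime divisor on a smooth model of $K$.

\begin{Definition}
For a nonzero rational $m$-canonical form $\omega\in(\Omega^d_{K/\C})^{\otimes m}$, set:
\[
\A(\omega,\,c\cdot\ord_E)\,:=\,c\,\Big(1+\frac{\ord_E(\omega)}{m}\Big).
\]
For the trivial valuation $v$, set $\A(\omega,v):=0$.
\end{Definition}

Thus $\omega$ is regular on the smooth projective models of $K$ if and only if $\A(\omega,\ord_E)\geqslant1$ for all $E$. The behaviour of $\A$ under finite extensions and products is described in Proposition~\ref{product} below.

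\subsection{The basic forms}
Let $K:=\C(X)$, and let $K'$ be the function field of the irreducible variety $X\times_T\widetilde T$. Then $K'/K$ is Galois with group $G$. Dividing~\eqref{Fermat} by $M$, we introduce the function $u\in K$ given by:
\begin{equation}\label{u}
u\,=\,\xi^a/M,\qquad u-1\,=\,\eta^b/M.
\end{equation}
These relations show that $K'$ is a finite extension of the function field $K''$ of the product:
\[
\widetilde T\times(\PP^2)^I\times\PP^1_u.
\]

Let $m>0$ be a multiple of $30$, and let $\theta\neq0$ be a $G$-invariant $m$-canonical form which is regular on the smooth projective models of $\widetilde T$. On $\PP^2$ and on $\PP^1$, take:
\[
\phi\,:=\,\frac{(dx\wedge dy)^{\otimes m}}{f^{\,4m/5}},
\qquad
\psi\,:=\,\frac{(du)^{\otimes m}}{\big(u\,(u-1)\big)^{29m/30}}.
\]
The exterior product:
\[
\omega_\theta\,:=\,\theta\boxtimes\phi^{\boxtimes I}\boxtimes\psi
\]
is $G$-invariant. Hence it is a rational $m$-canonical form on $X$.

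The divisor of $\phi$ is $m\,(\frac15L-\frac45\Delta)$. So, extending $\mathsf a$ by homogeneity, we have for every divisorial or trivial valuation $w$ of $\C(x,y)$:
\begin{equation}\label{A phi}
\A(\phi,w)\,=\,\mathsf a(w)+\tfrac15\max\{0,-w(x),-w(y)\}.
\end{equation}
The log discrepancies of $\psi$ at $0,1,\infty$ are $\frac1{30},\frac1{30},\frac{14}{15}$. So for valuations $w$ of $\C(u)$ we may write:
\begin{equation}\label{A psi}
\A(\psi,w)\,=\,\mathsf b(w)+\tfrac2{15}\max\{0,-w(u)\},
\end{equation}
where $\mathsf b$ is homogeneous, with:
\[
\mathsf b(\ord_0)=\mathsf b(\ord_1)=\tfrac1{30},\qquad
\mathsf b(\ord_\infty)=\tfrac45,\qquad
\mathsf b(\ord_c)=1\quad(c\neq0,1,\infty).
\]

\subsection{Controlling the poles}

\begin{Proposition}\label{regular}
Let $h\neq0$ be a $G$-invariant polynomial in the variables $x_i,y_i,u$, of total degree at most $2m/15$. Then $h\cdot\omega_\theta$ is regular on the smooth projective models of $X$.
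\end{Proposition}

\begin{proof}
Let $E$ be a prime divisor on a smooth model of $K$, and let $v$ be an extension of $\ord_E$ to $K'$. Its inertia group is a cyclic subgroup of $G$, of some order $e\leqslant e_0$, and its value group is $\frac1e\Z$. Denote by $v_T$, $v_i$, $v_u$ the restrictions of $v$ to $\C(\widetilde T)$, $\C(x_i,y_i)$, $\C(u)$.

Let $\delta\geqslant0$ be the largest pole order of the functions $x_i,y_i,u$ at $v$. By Proposition~\ref{product} and by~\eqref{A phi}, \eqref{A psi}:
\[
\A(\omega_\theta,\ord_E)\,\geqslant\,\Sigma+\tfrac2{15}\,\delta,
\qquad\text{where}\quad
\Sigma\,:=\,\A(\theta,v_T)+\sum_{i\in I}\mathsf a(v_i)+\mathsf b(v_u)+\mathsf R,
\]
and where $\mathsf R$ is the remainder of that proposition for $v|_{K''}$. On the other hand, $v(h)/m\geqslant-\frac2{15}\,\delta$. Hence it suffices to prove that:
\[
\Sigma\,\geqslant\,1.
\]
Note that all the terms of $\Sigma$ are nonnegative.

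\medskip\noindent
{\em Case 1: $e>1$.}
Let $g\neq1$ lie in the inertia group. In each of the $5\,e_0$ copies of $I_0$, choose an index $i$ with $gi\neq i$.

If $v_i$ is nontrivial, it is of the form $c\cdot\ord_{E'}$ with $c\geqslant1/e$. Then Observation~\ref{plane estimates}~{\bf (iii)} gives $\mathsf a(v_i)\geqslant1/(5e)$.

If $v_i$ is trivial, so is $v_{gi}$, because $g$ preserves $v$. As $g$ acts trivially on the residue field, we have $v(x_{gi}-x_i)\geqslant1/e$. By Proposition~\ref{product}~{\bf (iv)}, the pair $\{i,gi\}$ then contributes at least $1/e$ to $\mathsf R$.

Summing over the copies, we get $\Sigma\geqslant5\,e_0/(5e)\geqslant1$.

\medskip\noindent
{\em Case 2: $e=1$.}
Now $v$ takes integer values on $K'$. If $v_T$ is nontrivial, then $\A(\theta,v_T)\geqslant1$, since $\theta$ is regular. If some nontrivial $v_i$ is centred in $L$ or satisfies $v_i(\Delta)=0$, then $\mathsf a(v_i)\geqslant1$ by Observation~\ref{plane estimates}~{\bf (ii)}.

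So we may assume that $v_T$ is trivial, and that every nontrivial $v_i$ is centred in $\Delta\setminus L$. Then $v(t)=0$, and:
\[
\nu\,:=\,v(M)\,=\,\sum_{i\in I}v_i(\Delta)
\]
is a nonnegative integer, which vanishes only if all the $v_i$ are trivial. By~\eqref{u}:
\begin{equation}\label{congruences}
v(u)\equiv-\nu\pmod a,\qquad v(u-1)\equiv-\nu\pmod b.
\end{equation}

\smallskip
If $\nu\geqslant30$, then $\sum_i\mathsf a(v_i)\geqslant1$ by Observation~\ref{plane estimates}~{\bf (i)}.

\smallskip
If $0<\nu<30$, then both $v(u)$ and $v(u-1)$ are nonzero by~\eqref{congruences}, since $a,b>30$. This forces $v_u$ to be centred at $\infty$, so that $\mathsf b(v_u)\geqslant4/5$. Moreover, some $v_i$ is nontrivial, and it contributes $\mathsf a(v_i)\geqslant1/5$.

\smallskip
Lastly, assume that $\nu=0$. If $v_u$ is centred at $0$, $1$ or $\infty$, then by~\eqref{congruences} it equals $c$ times the order function at this point, with $c>30$. Hence $\mathsf b(v_u)\geqslant1$. The same inequality holds if $v_u$ is centred at any other point. If $v_u$ is trivial, then all the restrictions are trivial, and $\mathsf R\geqslant1$ by Proposition~\ref{product}~{\bf (iii)}.
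\end{proof}

\begin{proof}[Proof of Theorem~\ref{acyclic}]
In view of Proposition~\ref{X acyclic}, it remains to show that $X$ is of general type. We check that, for $m$ large and divisible, the ratios of the regular forms $h\cdot\omega_\theta$ generate a field of transcendence degree $2N+4$.

Fix $\theta$, and let $h$ run through $1$, $u$, the elementary symmetric polynomials in the $x_i$, and those in the $y_i$. These choices are allowed once $2m/15\geqslant N$. All the functions $u,x_i,y_i$ are algebraic over the resulting ratios.

Next, take $h=1$ and vary $\theta$. Since $\widetilde T$ is of general type, it has regular pluricanonical forms $s_0,\dots,s_3$ of the same weight such that the three functions $s_j/s_0$ are algebraically independent. The coefficients of the polynomials:
\[
\prod_{g\in G}\big(Z\cdot g^*s_0-g^*s_j\big)
\qquad{\scriptstyle(j\,=\,1,\,2,\,3)}
\]
are regular $G$-invariant forms of the same weight, and each $s_j/s_0$ is algebraic over their ratios. Raising the nonzero coefficients to a suitable power, we obtain forms $\theta$ of weight $m$ such that $\C(\widetilde T)$ is algebraic over their ratios.

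Thus $K''$ is algebraic over the field generated by all these ratios, as desired.
\end{proof}

\section{\bf Killing the Fundamental Group}\label{killing}

The variety $X$ is not simply connected, since $\pi_1(X)$ surjects onto $G$. Fortunately, the passage from acyclic to contractible can be made in general.

\begin{Proposition}\label{Weil}
Let $X$ be a smooth acyclic affine variety of general type, of dimension $d\geqslant1$. Then for every $k\geqslant1$, there exist infinitely many pairwise non-birational smooth contractible affine varieties of general type, of dimension $2d+k$.
\end{Proposition}

\begin{proof}
Let $\sigma$ be a general polynomial on $\C^k$ of degree $2r$, where $r\geqslant k+2$, and let $H=\{w^2=\sigma\}\to\C^k$ be the associated double covering. Let $Y\to\C^k$ be the Weil restriction of $X\times H$ along this covering. Explicitly, given a closed embedding $X\subset\C^{d'}$:
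\[
Y\,=\,\big\{(s,p,q)\in\C^k\times\C^{d'}\times\C^{d'}:\ p+w\,q\ \text{satisfies the equations of $X$ modulo}\ w^2-\sigma(s)\big\}.
\]
It is affine, and smooth over $\C^k$ by~\cite[\S7.6]{BLR}.

\medskip\noindent
{\em Step 1: $Y$ is contractible.}
The fibre of $Y$ over $s$ is $X\times X$ if $\sigma(s)\neq0$, and it is the tangent bundle of $X$ if $\sigma(s)=0$. Thus $Y$ is acyclic, by Observation~\ref{acyclic fibres}.

Over $\{\sigma\neq0\}$, the variety $Y$ is a fibre bundle whose monodromy exchanges the two factors of $X\times X$. Fix $x_0\in X$. The section $s\mapsto(s,x_0,0)$ yields a surjection:
\[
\big(\pi_1(X)\times\pi_1(X)\big)\rtimes\pi_1(\{\sigma\neq0\})\ \longrightarrow\ \pi_1(Y).
\]
Since this section is defined over all of $\C^k$, the group $\pi_1(\{\sigma\neq0\})$ has trivial image. Hence $(g,1)$ and $(1,g)$ have the same image, for every $g\in\pi_1(X)$. The two factors commute with each other, so $\pi_1(Y)$ is abelian. Therefore $\pi_1(Y)=H_1(Y,\Z)=0$, and $Y$ is contractible by the theorems of Hurewicz and Whitehead.

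\medskip\noindent
{\em Step 2: $Y$ is of general type.}
Let $\overline X$ be a smooth projective model of $X$, and let $\overline H\to\PP^k$ be the smooth double covering which extends $H$. Its canonical bundle is the pullback of $\mathcal O(r-k-1)$, hence is ample. The variety $Y$ is birational to the quotient of:
\[
V\,:=\,\overline H\times\overline X\times\overline X
\]
by the involution $\iota$ which exchanges both the two sheets and the two factors. The fixed locus of $\iota$ is smooth of codimension $d+1\geqslant2$.

Let $\omega\neq0$ be a regular $\iota$-invariant pluricanonical form on $V$, and let $v$ be an extension to $\C(V)$ of a valuation $\ord_E$ of $\C(Y)$. If $v$ is unramified, then it takes integer values, and $\A(\omega,v)\geqslant1$. Otherwise its centre lies in the fixed locus. Choosing two local coordinates $z_1,z_2$ which vanish on this locus, we get:
\[
\A(\omega,v)\,\geqslant\,v(z_1)+v(z_2)\,\geqslant\,\tfrac12+\tfrac12.
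\]
So $\omega$ is regular on the smooth projective models of $Y$. Since $V$ is of general type, the ratios of its invariant forms have full transcendence degree, as in the proof of Theorem~\ref{acyclic}. Thus $Y$ is of general type.

\medskip\noindent
{\em Step 3: Varying $r$.}
Fix an even $m$ such that $\overline X$ has a nonzero regular $m$-canonical form $s_0$. The exterior products of $s_0\boxtimes s_0$ with the pullbacks of sections of $\mathcal O_{\PP^k}(m(r-k-1))$ are $\iota$-invariant. Hence the $m$-th plurigenus of $Y$ tends to infinity with $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{Weil} to the variety of Theorem~\ref{acyclic}. This covers every dimension:
\[
n\,\geqslant\,2\cdot9\,636\,484+1\,=\,19\,272\,969.\qedhere
\]
\end{proof}

\section{\bf Some Technical Details}\label{details}

\subsection{Morphisms with acyclic fibres}

\begin{Observation}\label{acyclic fibres}
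Let $\pi\colon Y\to Z$ be a smooth morphism of smooth varieties, of relative dimension $d$, all of whose fibres are acyclic. Then for every local system $\cL$ of $\Lambda$-vector spaces on $Z$:
\[
H^k_c(Y,\pi^*\cL)\,\cong\,H_c^{k-2d}(Z,\cL).
\]
In particular, if $Z$ is acyclic, so is $Y$.
\end{Observation}

\begin{proof}
The stalks of $R^k\pi_!\Lambda$ are the groups $H^k_c$ of the fibres. Hence they vanish for $k\neq2d$, and the trace map $R^{2d}\pi_!\Lambda\to\Lambda$ is an isomorphism. We conclude by the projection formula.
\end{proof}

Note that no local triviality is required of $\pi$.

\subsection{Filling in affine spaces}
The following is a form of N\'eron's smoothening process (cf.~\cite[Chapter~3]{BLR}).

\begin{Proposition}\label{dilatation}
Let $P$ be a smooth irreducible affine variety of dimension $d$, and let $D\subset\C$ be a finite set. For each $c\in D$, let $\varphi_c$ be a point of $P$ with values in $\C((t-c))$. Then $P\times(\C\setminus D)\to\C\setminus D$ extends to a smooth morphism $T\to\C$, with $T$ affine, such that for each $c\in D$ the fibre over $c$ is $\C^d$ and $\varphi_c$ extends to a section over $\C[[t-c]]$.
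\end{Proposition}

\begin{proof}
Choose a closed embedding $P\subset\C^r$, with coordinates $x$, and put $\Pi(t):=\prod_{c\in D}(t-c)$. Let $s$ be a large integer. By the Chinese remainder theorem, there exists $\varphi\in\C[t,1/\Pi]^r$ with $\varphi\equiv\varphi_c$ modulo $(t-c)^s$ for all $c\in D$. Define $T$ as the Zariski closure in $\C\times\C^r$ of:
\[
\big\{(t,y)\,:\ \Pi(t)\neq0,\quad\varphi(t)+\Pi(t)^s\,y\in P\big\}\ \cong\ P\times(\C\setminus D).
\]
It is integral, hence flat over $\C$.

Fix $c\in D$, and write $\tau=t-c$ and $R=\C[[\tau]]$. Schematic closure commutes with the flat base change to $R$. After an affine change of the coordinates $y$ over $R$, we have $x=\varphi_c+\tau^sy$. So $\varphi_c$ extends, as the section $y=0$.

The tangent space of $P$ at $\varphi_c$ meets $R^r$ in a direct summand. Hence, after a change of coordinates in $\mathrm{GL}_r(R)$ which does not depend on $s$, the ideal of $P$ over $\C((\tau))$ contains polynomials:
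\[
g_j\,=\,(x-\varphi_c)_j+(\text{terms of degree}\geqslant2\text{ in }x-\varphi_c)
\qquad{\scriptstyle(j\,=\,d+1\,\cdots\,r)}.
\]
For $s$ large enough, $\tau^{-s}g_j(\varphi_c+\tau^sy)$ lies in $R[y]$ and is congruent to $y_j$ modulo $\tau$. Thus the fibre of $T$ over $c$ is a closed subscheme of:
\[
\{y_{d+1}=\cdots=y_r=0\}\,=\,\C^d.
\]
Being a nonempty divisor in $T$, it has dimension $d$, so it equals $\C^d$. Finally, a flat morphism with smooth fibres is smooth.
\end{proof}

\subsection{Log discrepancies on products}
Recall that the restriction of a divisorial valuation to a subfield containing $\C$ is either divisorial or trivial. This is a consequence of Abhyankar's inequality and of Zariski's characterization of divisorial valuations~\cite[Lemma~2.45]{KM}.

\begin{Proposition}\label{product}
{\bf (i)} If $K'/K$ is finite and $v'$ extends $v$, then $\A(\omega,v')=\A(\omega,v)$ for every rational pluricanonical form $\omega\neq0$ of $K$.

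\smallskip\noindent
Now let $K$ be the function field of a product $Z_1\times\cdots\times Z_s$, and let $v=c\cdot\ord_E$ be a divisorial valuation of $K$, with restrictions $v_j$ to $K_j:=\C(Z_j)$.

\smallskip\noindent
{\bf (ii)} There is a number $\mathsf R\geqslant0$ such that, for all nonzero rational $m$-canonical forms $\omega_j$ of $K_j$:
\[
\A(\omega_1\boxtimes\cdots\boxtimes\omega_s,\,v)\,=\,\sum_j\A(\omega_j,v_j)+\mathsf R.
\]

\noindent
{\bf (iii)} If all the $v_j$ are trivial, then $\mathsf R\geqslant c$.

\smallskip\noindent
{\bf (iv)} Given pairwise disjoint pairs $\{j,j'\}$ of distinct indices with $v_j,v_{j'}$ trivial, and nonconstant functions $g_j\in K_j$, $g_{j'}\in K_{j'}$, one has:
\[
\mathsf R\,\geqslant\,\sum_{\{j,j'\}}v(g_{j'}-g_j).
\]
\end{Proposition}

\begin{proof}
For a divisorial or trivial valuation $v$ of a function field $K$ of dimension $d$, let $\Omega_v\subset\Omega^1_{K/\C}$ be the $\mathcal O_v$-module generated by all the forms $dg/g$ with $g\in K^*$. If $v$ is trivial, then $\Omega_v=\Omega^1_{K/\C}$. If $v=c\cdot\ord_E$, then $\Omega_v$ is free with basis $dz_1/z_1,dz_2,\dots,dz_d$, where the $z_i$ are local coordinates at a general point of $E=\{z_1=0\}$. In both cases, for any generator $\Gamma$ of $\bigwedge^d\Omega_v$:
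\begin{equation}\label{generator}
\A(h\cdot\Gamma^{\otimes m},\,v)\,=\,v(h)/m.
\end{equation}

In the situation of {\bf (i)}, the function $z_1$ is a unit times $z_1'^{\,e}$, where $z_1'$ is a uniformizer of $v'$ and $e$ is the ramification index. Since the characteristic is zero, $z_1',z_2,\dots,z_d$ are local coordinates at a general point of the divisor of $v'$, and a generator $\Gamma$ for $v$ remains a generator for $v'$. This proves {\bf (i)}.

Next, choose such a generator $\Gamma_j$ for each $v_j$, and set:
\[
\mathsf R\,:=\,\A(\Gamma_1\wedge\cdots\wedge\Gamma_s,\,v).
\]
As $\Omega_{v_j}\subset\Omega_v$, we have $\mathsf R\geqslant0$, and {\bf (ii)} follows from~\eqref{generator}.

When $v_j$ is trivial, we may take for $\Gamma_j$ the wedge product of the differentials of any transcendence basis of $K_j$. The elements of this basis are units at $v$. So in the situation of {\bf (iii)}, the form $\Gamma_1\wedge\cdots\wedge\Gamma_s$ is regular at the generic point of $E$, and $\mathsf R\geqslant c$.

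In the situation of {\bf (iv)}, we arrange that $dg_j$ and $dg_{j'}$ are factors of $\Gamma_j$ and $\Gamma_{j'}$. Then:
\[
dg_j\wedge dg_{j'}\,=\,(g_{j'}-g_j)\cdot dg_j\wedge\frac{d(g_{j'}-g_j)}{g_{j'}-g_j}
\ \in\ (g_{j'}-g_j)\cdot\textstyle\bigwedge^2\Omega_v,
\]
and taking the product over all pairs gives the desired estimate.
\end{proof}

\end{document}
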